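\documentclass[10pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Lam}{\Lambda}
\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\lss}{\lesssim_*}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\sK}{\mathsf K}
\newcommand{\sS}{\mathsf S}
\newcommand{\sD}{\mathsf D}
\newcommand{\sT}{\mathsf T}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bP}{\boldsymbol\Psi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
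\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Global water waves over strong topography]{Global existence and scattering for three-dimensional gravity water waves with strong topography variations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textit{Abstract}. We study the full gravity water waves equations in three space dimensions. The bottom is flat far away and is otherwise an arbitrary Lipschitz graph: neither its amplitude nor its slope is small. We prove two results.
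\begin{itemize}
\item[1).] \textbf{Global existence.} If the bottom has no trapped mode, then small smooth localized data generate global solutions, which scatter to linear waves over the flat bottom.
\item[2).] \textbf{Trapped modes are exceptional.} For every shape $b$, the depth $h=1-\beta b$ has no trapped mode, except for at most finitely many amplitudes $\beta\in[0,1]$.
\end{itemize}
The long time theory over strong topography gives a lifespan of order $1/\e$ for waves of size $\e$. Global solutions were known in infinite depth and over a flat bottom.

\section{Introduction}

\subsection{The water waves system with strong bottom topography variations}

This paper concerns the lifespan of small surface waves in an ocean whose bottom varies as much as its depth. We normalize gravity and the depth at infinity to $1$. The fluid occupies $\{(x,y)\in\R^2\times\R:\ -h(x)<y<\eta(t,x)\}$, and we always assume that
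\begin{equation}\label{bottom}
h\ \text{is Lipschitz},\qquad \min h>0,\qquad h=1\ \text{outside a compact set}.
\end{equation}
Let $\psi$ be the surface trace of the velocity potential. The Zakharov--Craig--Sulem equations are
\begin{equation}\label{WW}
\left\{\begin{aligned}
&\p_t\eta=G(\eta)\psi,\\
&\p_t\psi=-\eta-\tfrac12|\na\psi|^2+\tfrac12(1+|\na\eta|^2)B^2,
\end{aligned}\right.
\qquad B=\frac{G(\eta)\psi+\na\eta\cdot\na\psi}{1+|\na\eta|^2}.
\end{equation}
Here $G(\eta)\psi=(\p_y\phi-\na\eta\cdot\na_x\phi)|_{y=\eta}$, where $\phi$ is the variational harmonic extension of $\psi$ with the Neumann condition on the bottom. We write $V=\na\psi-B\na\eta$ for the horizontal velocity at the surface and $a=1+\p_tB+V\cdot\na B$ for the Taylor coefficient.

The local Cauchy theory over uneven bottoms is due to Lannes \cite{La} and, with no regularity assumption on the bottom, to Alazard, Burq and Zuily \cite{ABZ2}. For waves of amplitude $\e$ over topography of amplitude $\beta$, Alvarez-Samaniego and Lannes \cite{AL} obtained the existence time $1/\max(\e,\beta)$, uniformly in the shallow water limit. Since then, much work has gone into showing that a strong topography, $\beta\sim1$, does not shorten the life of the waves.

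The time $1/\e$ was reached by Bresch and M\'etivier \cite{BM} for the shallow water equations, and by M\'esognon-Gireau \cite{MG} for water waves with surface tension. Li, Saut and Xu \cite{LSX}, whose paper is our starting point, reached it for a class of Chazel's Boussinesq-like systems \cite{Ch}. They treat small bottom slopes in one and two horizontal dimensions, and slopes of order one in one horizontal dimension. For \eqref{WW} itself, Fradin and Melinand \cite{FM} recently obtained a large time result on the scale $1/\e$ which is uniform in the shallow water parameter.

Dispersion gives much more when the problem is translation invariant. Small localized three-dimensional waves are global in infinite depth, by Germain, Masmoudi and Shatah \cite{GMS} and Wu \cite{Wu}, and over a flat bottom, by Wang \cite{Wa}. We know of no global result for \eqref{WW} over an uneven bottom, even a nearly flat one. Our aim is to prove such a result for bottoms of any size.

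\subsection{Main results}

Set
\[
\Lam=\sqrt{|D|\tanh|D|},\qquad u=\eta+i\Lam\psi,\qquad \Omega=x_1\p_2-x_2\p_1 .
\]
Linear waves over the flat bottom are $u=e^{-it\Lam}u_0$. We denote by $Z^\ga$ a product of $|\ga|$ vector fields taken from $\{\p_1,\p_2,\Omega\}$, in any order.

\begin{defi}
A \emph{trapped mode} of the bottom $h$ is an eigenfunction in $L^2(\R^2)$ of the self-adjoint operator $G(0)$.
\end{defi}

\begin{theorem}[Global existence and scattering]\label{thm1}
There is an absolute even integer $N\geq 20$ with the following property. Let $h$ satisfy \eqref{bottom} and have no trapped mode. Then there are $\de_*>0$ and $C>0$ such that, if $\eta_0,\psi_0$ are real Schwartz functions and $u_0=\eta_0+i\Lam\psi_0$ satisfies
\begin{equ\ation}
\end{equ\ation}
\begin{equation}\label{data}
\de_0:=\sum_{|\ga|\le N}\Bigl(\|Z^\ga u_0\|_{H^1}+\bigl\||D|^{-2/3}Z^\ga u_0\bigr\|_{L^2}\Bigr)\le\de_*,
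\end{equation}
then \eqref{WW} has a unique solution $(\eta,\psi)\in C(\R;H^\infty(\R^2)^2)$ with these data. It satisfies
\begin{equation}\label{bounds}
\sup_{t\in\R}\sum_{|\ga|\le N-1}\|Z^\ga u(t)\|_{L^2}+\|(\eta,\na\psi)\|_{L^2(\R;W^{N/2,\infty})}\le C\de_0,
\end{equation}
and there are $u_\pm\in H^{N-1}$ such that $\|u(t)-e^{-it\Lam}u_\pm\|_{H^{N-2}}\to0$ as $t\to\pm\infty$.
\end{theorem}

A trapped mode gives a time-periodic solution of the linearized equations, so the hypothesis is necessary for linear scattering. The second theorem shows that it almost always holds.

\begin{theorem}[Absence of trapped modes]\label{thm2}
(1). Let $b$ be Lipschitz and compactly supported, with $\max b<1$. Then $h=1-\beta b$ has no trapped mode, for all but finitely many $\beta\in[0,1]$.

(2). If $h$ is smooth and satisfies \eqref{bottom} and $x\cdot\na h\le2h$, then it has no trapped mode.
\end{theorem}

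\begin{remark}
(1). Part (2) covers seamounts which come arbitrarily close to the surface. It is a uniqueness condition of the classical Vainberg--Maz'ya type, see \cite{KMV}, and we include its short proof to have explicit examples.

(2). The Schwartz assumption is only qualitative. Long waves in the Boussinesq scaling of \cite{Ch,LSX} are $\eta_0=\e f(\sqrt\e x)$, $\psi_0=\sqrt\e g(\sqrt\e x)$. For arbitrary Schwartz profiles $f,g$ they have $\de_0=O(\e^{1/6})$, so over a fixed bottom without trapped modes they are global for small $\e$.

(3). The constant $\de_*$ depends on $h$. We do not claim uniformity for bottoms $h(\sqrt\e x)$ which stretch with the wavelength. In that limit, the results quoted above are not contained in ours.
\end{remark}

\subsection{Difficulties and strategies}

There are three obstacles.

\textbf{(1). Slow decay and near resonances.} Linear waves decay at best like $1/t$, and quadratic interactions of long waves are almost resonant. The topography also scatters frequencies, which makes weighted estimates of the profile difficult. We avoid them and use only rotations, whose commutators with the equation are localized near the topography. Angular regularity gives a global $L^2_tL^\infty_x$ bound, as it does for the Schr\"odinger equation \cite{Ta}; see \cite{GLNW} for such estimates in quadratic problems and \cite{DIPP} for the use of $\Omega$ in water waves. We treat the near resonances by the $U^2$--$V^2$ method of Hadac, Herr and Koch \cite{HHK} for KP-II.

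\textbf{(2). The bottom is not a small perturbation.} The operator $G(0)-\Lam^2$ is large, but it is smoothing and localized. We prove local decay at all frequencies, including zero, by the method of Kato and Agmon \cite{Ka,Ag}. As in \cite{RS}, the perturbation then becomes a source term for the flat equation.

\textbf{(3). Short waves stay near the topography.} The group velocity vanishes at high frequency. In the highest order energy estimate, the flow over the topography acts on slow short waves, and normal forms cannot remove this interaction to all orders. We remove its leading part with a time primitive of the velocity adapted to the true bottom. The remainder is localized and gains half a derivative, and a Doi multiplier \cite{Do} built into the energy absorbs it. The other cubic terms are handled by a modified energy, in the spirit of \cite{AD,HIT}.

\section{Preliminary}

\subsection{Notations}

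The $L^2$ inner product is $(f\,|\,g)$, and $\na^*=-\dv$. The space $C^r$ consists of functions with $r$ bounded derivatives, $C_b^\infty=\bigcap_rC^r$, and $\cH=\jb x^2L^2(\R^2;\mathbb C^2)$. In $L^pL^q$ the first exponent refers to time. Constants may depend on $h$ and $N$, but never on the time interval.

Frequencies $k$ lie in $2^{\mathbb Z}$, and $f_k=P_kf=\chi(|D|/k)f$ is a Littlewood--Paley decomposition. In an estimate with largest frequency $k_{\max}$, we write $\lss$ for $\ls$ with an extra factor $\jb{k_{\max}}^C$, where $C$ is \emph{absolute}.

We write $\Psi^m=\Op S^m_{1,0}$, with symbol bounds uniform in $x$, and use the standard calculus in the weighted classes $\jb x^{-\nu}\Psi^m$. Let $\Pi(\xi)$ be smooth and radial, equal to $0$ for $|\xi|\le1$ and to $1$ for $|\xi|\ge2$. Let $\tL$ be a smooth positive radial symbol equal to $\Lam$ for $|\xi|\ge\frac12$. Taylor's formula gives the following two facts. The linear maps involved are continuous, commute with translations and preserve weights.
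\begin{itemize}
\item[(P1)] If $A\in\Psi^m$ annihilates constants, then $A=A'\cdot\na$, where $A'\in\Psi^{m-1}$ is linear in $A$.
\item[(P2)] If $q\in S^m$, then $[\tL,\Op q]\in\Psi^{m-1/2}$ is a linear function of $\na_xq\in S^m$.
\end{itemize}
Consider a smooth map $\bu\mapsto A(\bu)\in\jb x^{-\nu}\Psi^m$, defined for $\bu\in C^\infty_b$ small in a fixed $C^{r_0}$. We call it \emph{regular} if for each seminorm there is an $r$, independent of $j$, such that this seminorm of $d^jA(\bu)(\bu_1,\dots,\bu_j)$ is at most $C_j(\|\bu\|_{C^r})\prod_i\|\bu_i\|_{C^r}$ for all $j\ge0$.

Let $\cI F(t)=\int_0^te^{-i(t-s)\Lam}F(s)\,ds$. The norm $\|f\|_{V^p}$ is the sum of $\|f\|_{L^\infty L^2}$ and the $p$-variation in $L^2$ of $e^{it\Lam}f$. Functions on $[0,T)$ are right-continuous and are extended by zero. The space $U^p$ is the atomic space with atoms $\sum_j1_{[t_j,t_{j+1})}e^{-it\Lam}f_j$, where $\sum_j\|f_j\|^p_{L^2}\le1$. We use the following results of \cite[Section 2]{HHK}.
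\begin{itemize}
\item[(U1)] $U^2\subset V^2\subset V^3\subset U^4$. Linear $L^p_t$ estimates for free waves extend to $U^p$, and bilinear $L^2L^2$ estimates extend to $U^2\times U^2$.
\item[(U2)] $\|\cI F\|_{U^2}\ls\sup\{|\int_0^T(F\,|\,v)dt|:\ \|v\|_{V^2}\le1\}$.
\item[(U3)] A linear operator of norm at most $1$ on $U^4$ and at most $\vartheta\le1$ on $U^2$ has norm $\ls\vartheta(1+|\log\vartheta|)$ on $V^2$.
\item[(U4)] Split $f=f^{\rm lo}+f^{\rm hi}$, where $f^{\rm lo}$ is a smooth Fourier cutoff of $f$ to $|\tau+\Lam(\xi)|\le L$. Both projections are bounded on $V^p$, and $\|f^{\rm hi}\|_{L^2L^2}\ls L^{-1/2}\|f\|_{V^2}$.
\end{itemize}
For $f$ of class $C^1$ on $[0,T]$, Plancherel's theorem also gives
\begin{equation}\label{mod}
\|f^{\rm hi}\|_{L^2L^2}\ls L^{-1}\|(\p_t+i\Lam)f\|_{L^2(0,T;L^2)}+L^{-1/2}\|f\|_{L^\infty L^2}.
\end{equation}

\subsection{Technical lemmas}

We begin with the Dirichlet--Neumann operator. Let $G^\flat(\eta)$ be the operator for $h=1$, so that $G^\flat(0)=\Lam^2$. Put $\lambda=\bigl((1+|\na\eta|^2)|\xi|^2-(\na\eta\cdot\xi)^2\bigr)^{1/2}$. We recall the shape derivative formula \cite{La,ABZ1}:
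\begin{equation}\label{shape}
dG(\eta)(\dot\eta)\psi=-G(\eta)(B\dot\eta)-\dv(V\dot\eta).
\end{equation}

\begin{lemma}\label{lemDN}
(1). For small $\eta$, the operator $G(\eta)\in\Psi^1$ is symmetric and annihilates constants. The map $\eta\mapsto G(\eta)-\Op(\Pi\lambda)$ is regular with values in $\Psi^0$.

(2). The operator $G(\eta)-G^\flat(\eta)$ has a Schwartz kernel, and is regular with values in $\jb x^{-1}\Psi^0$. The same holds for the derivatives of $G(\eta)$ of any positive order with respect to horizontal rigid motions of the bottom, with $r$ independent of this order.

(3). $\cK:=G(0)-\Lam^2=\na^*\sK\na$, where $\sK$ is self-adjoint and has a Schwartz kernel.
\end{lemma}

Here and below, a Schwartz kernel means a kernel in $\cS(\R^2\times\R^2)$.

\begin{proof}
\textbf{Step 1. Green functions.} Fix $0<h_0<\min h$. Let $\Gamma$ be the Green function of $\{-h<y<1\}$, with the Dirichlet condition on top and the Neumann condition on the bottom. Let $\Gamma^\flat$ be that of $\{-1<y<1\}$. Map the second domain onto the first by the map which is the identity for $y\ge-h_0$ and is affine in $y$ below. The Laplacian becomes $\dv P\na$, where $P-\mathrm{Id}$ is bounded and has compact support in $\{y\le-h_0\}$.

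By the Poincar\'e inequality the associated form is coercive. It remains so after conjugation by $e^{c|x-x_0|}$ for small $|c|$. Hence both Green functions decay exponentially in $|x-x'|$, in local $H^1$ norms. The resolvent identity reads
\[
W(X,X'):=(\Gamma-\Gamma^\flat)(X,X')=-\int(P-\mathrm{Id})\na\Gamma(X,\cdot)\cdot\na\Gamma^\flat(\cdot,X').
\]
With interior estimates for harmonic functions, it gives
\begin{equation}\label{W}
|\p^\alpha W(X,X')|\le C_\alpha e^{-c(|x|+|x'|)}\qquad\text{for }|y|,|y'|\le h_0/2.
\end{equation}

\textbf{Step 2. Layer potentials.} Green's formula gives $\sS(\eta)G(\eta)=\frac12+\sD(\eta)$. Here $\sS$ and $\sD$ have kernels $\Gamma$ and $(\p_{y'}-\na\eta(x')\cdot\na_{x'})\Gamma$, evaluated at $y=\eta(x)$, $y'=\eta(x')$. Applied to $\phi=1$, the same formula gives $(\frac12+\sD)1=0$.

These kernels are smooth and exponentially decaying away from $w:=x-x'=0$. Their singular parts are $(4\pi|w|)^{-1}(1+d_1^2)^{-1/2}$ and $(4\pi|w|)^{-1}d_2(1+d_1^2)^{-3/2}$, where
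\[
d_1=\frac{\eta(x)-\eta(x')}{|w|},\qquad d_2=\frac{\eta(x)-\eta(x')-w\cdot\na\eta(x')}{|w|^2}.
\]
Their derivatives $\p_x^\alpha\p_w^\nu$ are $O(|w|^{-1-|\nu|})$. Replacing $d_1$ by $\na\eta(x)\cdot w/|w|$ in the first one produces an error with derivatives $O(|w|^{-|\nu|})$. All differentials in $\eta$ obey the same bounds, with the same number of derivatives of $\eta$. A dyadic decomposition in $w$ now shows that $\sD$ is regular in $\Psi^{-1}$, and that $\sS-\Op(\Pi/(2\lambda))$ is regular in $\Psi^{-2}$.

By the jump relation, $\sS(0):H^{-1/2}\to H^{1/2}$ has the inverse $G(0)+|D|\coth|D|$. So $\sS(\eta)$ is invertible for small $\eta$, and $\sS(\eta)^{-1}\in\Psi^1$ by Beals' theorem \cite{Be}. The differentials of $\sS^{-1}$ are sums of products of $\sS^{-1}$ with operators $\sS^{-1}d^l\sS$ of order zero. In Beals' commutator seminorms, Leibniz' rule bounds such products with no loss depending on the number of factors. Thus $\sS^{-1}$ is regular, and (1) follows.

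\textbf{Step 3. The bottom.} The bottom enters only through $W$. A derivative with respect to a rigid motion applies $Z_x+Z_{x'}$ to $W$, which preserves \eqref{W} with a smaller $c$. Every term of the operators in (2) contains such a factor, and (2) follows. Finally, the Fourier transform of the kernel of $\cK$ is a Schwartz function of $(\xi,\xi')$ which vanishes for $\xi=0$ and for $\xi'=0$. Taylor's formula gives $\cK=\na^*\sK\na$, and we replace $\sK$ by $\frac12(\sK+\sK^*)$.
\end{proof}

The next lemma is the only place where the spectral hypothesis enters. For $\mu\notin[0,\infty)$, put $\sT(\mu)=\na(\Lam^2-\mu)^{-1}\na^*$.

\begin{lemma}[Local decay]\label{lemLAP}
(1). The operator $\sT(\mu)\sK$ is compact on $\cH$. It extends norm-continuously to each of the closed half-planes $\pm\IM\mu\ge0$, and tends to zero at infinity. The operator $1+\sT(\mu)\sK$ is not invertible exactly when $\mu$ is a positive eigenvalue of $G(0)$. Trapped modes are Schwartz functions.

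(2). Assume that there is no trapped mode. If $p,p^1\in C([0,T];\cH)$ satisfy
\begin{equation}\label{Volterra}
p(t)+\int_0^t\na\frac{\sin((t-s)\Lam)}{\Lam}\na^*\sK p(s)\,ds=p^1(t),
\end{equation}
then $\|p\|_{L^2\cH}\ls\|p^1\|_{L^2\cH}$.
\end{lemma}

\begin{proof}
(1). Put $s=g(\rho)=\rho\tanh\rho$. Then $\sT(\mu)\sK=\int_0^\infty(s-\mu)^{-1}e(s)\,ds$, where
\[
e(s)p=\frac{\rho^3}{4\pi^2g'(\rho)}\int_{\mathbb S^1}e^{i\rho\theta\cdot x}\,\theta\,\bigl(\theta\cdot\widehat{\sK p}(\rho\theta)\bigr)\,d\theta .
\]
The operator $e(s)$ is compact on $\cH$ and is $O(s)$ at $s=0$. Extended by zero to $s<0$, it is H\"older continuous and rapidly decreasing. The continuity statements follow from the Plemelj--Privalov theorem.

Suppose that $p+\sT(\mu)\sK p=0$, and set $f=\na^*\sK p\in\cS$. If $\mu\notin[0,\infty)$, then $p=\na\psi$ with $\psi=-(\Lam^2-\mu)^{-1}f\in\cS$ and $G(0)\psi=\mu\psi$. So $p=0$.

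If $\mu=0$, then $p\in L^2$ is curl free and $(|D|^{-1}\tanh|D|\,p+\sK p\,|\,p)=0$. For $p=\na\psi$ with $\psi\in\cS$, this form equals $(G(0)\psi\,|\,\psi)$. Restricting the Dirichlet integral to $y>-h_0$ shows that it is at least $(|D|^{-1}\tanh(h_0|D|)p\,|\,p)$. By density this holds for all curl free $p\in L^2$. So $p=0$.

If $\mu>0$, then $0=\IM(p\,|\,\sK p)=-\IM((\Lam^2-\mu\mp i0)^{-1}f\,|\,f)$. Hence $\hat f$ vanishes on the circle $g(|\xi|)=\mu$. Then $\psi=-(\Lam^2-\mu)^{-1}f$ is Schwartz, $p=\na\psi$ and $G(0)\psi=\mu\psi$.

Conversely, let $\psi$ be a trapped mode with eigenvalue $\mu$. The lower bound above gives $\mu>0$, and $(\Lam^2-\mu)\psi=-\cK\psi\in\cS$. Since $\hat\psi\in L^2$, the function $\widehat{\cK\psi}$ vanishes on the circle. So $\psi\in\cS$, and $\na\psi$ lies in the kernel of $1+\sT(\mu)\sK$. The Fredholm alternative completes the proof of (1).

(2). Extend $p^1$ by zero and solve \eqref{Volterra} on $[0,\infty)$. The solution grows at most exponentially, and its Laplace transform is $(1+\sT(-s^2)\sK)^{-1}\widetilde{p^1}(s)$. By (1), the inverse is holomorphic and bounded on $\RE s>0$. The Paley--Wiener theorem gives the estimate.
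\end{proof}

We turn to the flat flow. With $\mathsf t=\tanh\rho$, one computes
\[
4\Lam^3\Lam''=-\bigl(\mathsf t-\rho(1-\mathsf t^2)\bigr)^2-4\rho^2\mathsf t^2(1-\mathsf t^2).
\]
Therefore
\begin{equation}\label{disp}
\Lam'\le1,\qquad\Lam'(\rho)\sim\jb\rho^{-1/2},\qquad-\Lam''(\rho)\sim\rho\jb\rho^{-5/2}.
\end{equation}
Define $\|f\|_{S_k}=\|f\|_{L^2L^8}+k^{-2/5}\|f\|_{L^2L^\infty}$.

\begin{lemma}[Strichartz estimates]\label{lemStr}
With an absolute constant $C$, one has
\begin{gather}
\|f_k\|_{L^4L^4}\lss\|f_k\|_{V^3},\label{L4}\\
\|f_k\|_{S_k}\lss\textstyle\sum_{j\le C}\|\Omega^jf_k\|_{U^2},\label{ang}\\
\|\cI F_k\|_{V^2}+\|\cI F_k\|_{S_k}\lss k^{1/2}\|\jb x^2F\|_{L^2H^{-1}}.\label{source}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1. Reduction to one dimension.} Suppose that $\hat f=\rho^{-1/2}\hat w(\rho)e^{in\vartheta}$ in polar coordinates, where $w$ is a function on $\R$ with spectrum in $\{\rho\sim k\}$. Then $\|f\|_{L^2}\sim\|w\|_{L^2}$. By stationary phase, the Bessel function is $J_n(s)=\sum_\pm e^{\pm is}a_n^\pm(s)$, with $|\p^ja_n^\pm|\ls\jb n^C\jb s^{-1/2-j}$ for $j\le2$. Inserting this in the Hankel transform gives
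\begin{equation}\label{radial}
|f(x)|\ls\jb n^C(|x|+1/k)^{-1/2}\sum_\pm(\phi_k*|w|)(\pm|x|),\qquad\phi_k(s)=k\jb{ks}^{-2}.
\end{equation}

Let $E(t,s)=\int e^{i(s\rho-t\Lam(\rho))}\tilde\chi(\rho/k)\,d\rho$, with $\tilde\chi\in C_c^\infty(0,\infty)$. By \eqref{disp}, van der Corput's lemma and integration by parts,
\begin{equation}\label{E}
|E|\lss\min\bigl(k,(k|t|)^{-1/2}\bigr),\qquad |E|\lss k\jb{k(|t|+|s|)}^{-3}\ \text{ if }st<0\text{ or }|s|\le c\jb k^{-1/2}|t|.
\end{equation}
Take $n=0$ and $w=k^{1/2}E$ in \eqref{radial}. We find that the kernel of $e^{-it\Lam}P_k$ is $\lss|t|^{-1}$. The $TT^*$ argument and (U1) give \eqref{L4}.

\textbf{Step 2. Proof of \eqref{ang}.} Let $w=e^{-it\Lam}w_0$ with $\|w_0\|_{L^2}=1$, and let $J$ be any interval of length $R\ge1/k$. Then
\begin{equation}\label{oneD}
\|w\|^2_{L^2L^2(J)}\lss R,\qquad\|w\|^2_{L^2L^\infty(J)}\lss\min\bigl(kR,(R/k)^{1/2}\bigr).
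\end{equation}
The first bound is Plancherel's theorem in time. The second follows by $TT^*$, on estimating $\int\sup_{|s|\le R}|E(t,s)|\,dt$ by \eqref{E}. As $J$ is arbitrary, both bounds hold for $\phi_k*|w|$.

Consider the region $|x|+1/k\sim R$, and omit the factor $\jb n^C$. By \eqref{radial}, the $L^2L^2$ norm of $f$ there is $\lss R^{1/2}$, and its $L^2L^\infty$ norm is $\lss k^{1/2}\min(1,(k^3R)^{-1/4})$. By interpolation, its $L^2L^8$ norm is $\lss\min((k^3R)^{1/8},(k^3R)^{-1/16})$. Summing over dyadic $R\ge1/k$ gives
\[
\|f\|_{L^2L^8}\lss\jb n^C,\qquad\|f\|_{L^2L^\infty}\lss\jb n^Ck^{1/2}(1+|\log k|).
\]
We sum over $n$, at the price of two more angular derivatives, and apply (U1).

\textbf{Step 3. Proof of \eqref{source}.} The norm on the right controls $\jb D^{-1}F$ in $L^1_xL^2_t$. By Minkowski's inequality and translation invariance, it suffices to treat the point source $F=g(t)\delta_{x=0}$. Plancherel's theorem gives
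\[
\Bigl\|\int_Je^{it\Lam}F_k\,dt\Bigr\|_{L^2}\lss k^{1/2}\|g\|_{L^2(J)}
\]
for every interval $J$. This proves the $V^2$ bound.

For the $S_k$ bound, use \eqref{radial} with $n=0$ and $w=k^{1/2}(1_{t>0}E)*_tg$. By \eqref{E}, we may replace $1_{t>0}$ by $1_{s>0}$, with an error $\lss k^{1/2}(\phi_k*|g|)(t)$. After this replacement, $|w|$ is bounded by a free wave of norm $\lss k^{1/2}\|g\|_{L^2}$. Both terms satisfy \eqref{oneD} with the factor $k\|g\|^2_{L^2}$, and we conclude as in Step 2.
\end{proof}

Given frequencies $k_1,k_2,k_3$, set
\begin{equation}\label{L}
L=c\,k_{\min}k_{\max}^2\jb{k_{\max}}^{-3}\le1,
\end{equation}
with a small absolute $c>0$. In the next lemma $f_j$ has frequency $\sim k_j$, and any factor may be replaced by its conjugate.

\begin{lemma}[Multilinear estimates]\label{lemTri}
(1). Let $\cM$ be a trilinear form on functions of $x$ which only couples frequencies with $|\xi_1+\xi_2+\xi_3|\le L$. Then
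\begin{equation}\label{split}
\int\cM(f_1,f_2,f_3)\,dt=\int\cM(f_1^{\rm hi},f_2,f_3)+\cM(f_1^{\rm lo},f_2^{\rm hi},f_3)+\cM(f_1^{\rm lo},f_2^{\rm lo},f_3^{\rm hi})\,dt.
\end{equation}
If, at these frequencies, $\cM$ has norm at most $1$ on $L^2\times L^4\times L^4$ and its permutations, then
\begin{equation}\label{tri}
\Bigl|\int\cM(f_1,f_2,f_3)\,dt\Bigr|\lss k_{\min}^{-1/2}k_{\max}^{-1}\prod_j\|f_j\|_{V^2}.
\end{equation}

(2). If $k_1\ll k_2$, then $\|f_1f_2\|_{L^2L^2}\lss(k_1/k_2^2)^{1/4}\|f_1\|_{V^2}\|f_2\|_{V^2}$.
\end{lemma}

\begin{proof}
(1). Order the numbers $|\xi_j|$ as $\rho_1\le\rho_2\le\rho_3\le\rho_1+\rho_2+L$. By \eqref{disp},
\[
\Lam(\rho_1)+\Lam(\rho_2)-\Lam(\rho_3)\ge\int_0^{\rho_1}\bigl(\Lam'(s)-\Lam'(s+\rho_2)\bigr)ds-L\ge c'\rho_1\rho_2^2\jb{\rho_2}^{-5/2}-L\ge10L .
\]
The other combinations of signs are at least as large in absolute value. So three factors of low modulation do not interact, which is \eqref{split}. Then (U4) and \eqref{L4} give \eqref{tri}.

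(2). For free waves, the Cauchy--Schwarz inequality bounds the square of the constant by
\[
\sup_{\tau,\zeta}\int_{|\xi|\sim k_1,\ |\zeta-\xi|\sim k_2}\delta\bigl(\tau\pm\Lam(\xi)\pm\Lam(\zeta-\xi)\bigr)\,d\xi\lss k_1/k_2^2.
\]
Indeed, the radial derivative of the phase has modulus at least $\Lam'(|\xi|)-\Lam'(|\zeta-\xi|)\gtrsim k_2^2\jb{k_2}^{-5/2}$. So the constant is $\lss(k_1/k_2^2)^{1/2}$ on $U^2\times U^2$. It is $\lss1$ on $U^4\times U^4$. We apply (U3) in each variable.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We fix a large absolute integer $\sigma$, much larger than the exponents hidden in $\lss$, and put $M=4\sigma$. The symbol seminorms used below are finite in number and are determined by $M$. The integer $N$ affects the number of terms and the order of the differentials that occur, but not these seminorms. By Lemma \ref{lemDN}, a single index $r=r(M)$ therefore controls all of them. We choose $N$ last, much larger than $r+M$.

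\subsection{Reduction of the system}

Let $(\eta,\psi)$ be a small solution with values in $\cS$. Put $\sv_\ga=(Z^\ga\eta,\na Z^\ga\psi)$ and $\bu=(\sv_\ga)_{|\ga|\le N/2}$. All coefficients below are functions of $\bu$, whose components we regard as independent variables in $C_b^\infty$.

\begin{defi}\label{defclass}
A linear map $\bw\mapsto A[\bw]\in\Psi^m$ is \emph{covariant} if it commutes with translations and is continuous from $\jb x^{-\nu}C_b^\infty$ to $\jb x^{-\nu}\Psi^m$ for $0\le\nu\le3$. It is \emph{localized} if it is continuous from $C_b^\infty$ to $\jb x^{-1}\Psi^m$.

The class $\bP^m$ consists of the regular maps $A(\bu)\in\Psi^m$ such that $A(0)$ is a Fourier multiplier plus an operator with Schwartz kernel, and $dA(0)$ is a covariant map plus a localized map. We write $A\in\bP^m_0$ if also $A(0)=0$.
\end{defi}

These classes obey the usual rules for products, adjoints, commutators and finite parametrices. By \eqref{shape},
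\[
dG(0)(\dot\eta)=-G(0)\dot\eta G(0)-\dv(\dot\eta\na\,\cdot\,).
\]
Its flat part is covariant of order $0$, since the symbols of orders $2$ and $1$ cancel. The other terms contain $\cK$ and are localized. With Lemma \ref{lemDN}, this gives $G-\Op(\Pi\lambda)\in\bP^0$. Using (P1), and replacing time derivatives by means of \eqref{WW}, we see that multiplication by $B$, $V$, $a-1$ or their time derivatives belongs to $\bP_0^0$.

Expanding \eqref{WW}, we get
\begin{equation}\label{equ}
(\p_t+i\Lam)u=\cK\psi+\cN,\qquad\cN=\cN_2+\cN_{\rm loc}+\cN_3,
\end{equation}
where $\cN_3$ collects the terms of degree at least three, and
\begin{align*}
\cN_2&=-\Lam^2(\eta\Lam^2\psi)-\dv(\eta\na\psi)+\tfrac i2\Lam\bigl((\Lam^2\psi)^2-|\na\psi|^2\bigr),\\
\cN_{\rm loc}&=-\cK(\eta G(0)\psi)-\Lam^2(\eta\cK\psi)+i\Lam\bigl(\cK\psi\,\Lam^2\psi+\tfrac12(\cK\psi)^2\bigr).
\end{align*}
This form loses derivatives. For the energy estimate we use Alinhac's good unknowns. Set
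\[
\varphi_\ga=Z^\ga\psi-BZ^\ga\eta,\qquad Y_\ga=(Z^\ga\eta,\jb D^{-1/2}\na\varphi_\ga),\qquad\bY=(Y_\ga)_{|\ga|\le N},
\]
\[
q=\Op\bigl(\Pi(2\xi)\Lam(\xi)\sqrt{\lambda/|\xi|}\bigr),\qquad z_\ga=\Pi(D)\bigl(\sqrt a\,Z^\ga\eta+iq\varphi_\ga\bigr),\qquad\bz=(z_\ga)_{|\ga|=N}.
\]
We denote the linear parts of $\bY$ and $\bz$ by $\bY^0$ and $\bz^0$. In particular $z^0_\ga=\Pi(D)Z^\ga u$.

\begin{lemma}\label{lemRed}
(1). For $|\ga|\le N$, the function $Z^\ga\cN$ is a finite sum of terms $m_0(D)\cR\,\sv_{\ga'}$, with $|\ga'|\le|\ga|$, $m_0(D)\in\{\p_1,\p_2,\Lam\}$ and $\cR\in\bP^1_0$.

(2). For $|\ga|\le N$,
\begin{equation}\label{recon}
Y_\ga\in\bP^{-\min(N-|\ga|,2)}(\bz,\bar\bz)+\bP^{-M-2}\bY .
\end{equation}

(3). One has
\begin{equation}\label{eqz}
(\p_t+i\tL)\bz=\cB\bz+\cC\bz+\cC'\bar\bz+\cR\bY+\cE\bY .
\end{equation}
Here $\cB$ is scalar and skew-adjoint with $\cB+V\cdot\na\in\bP_0^{1/2}$. Moreover $\cC,\cC'\in\bP^0_0$, $\cR\in\bP_0^{-M}$, and $\cE$ is a fixed operator with Schwartz kernel.
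\end{lemma}

\begin{proof}
\textbf{Step 1. Differentiating the equations.} Write \eqref{WW} as $\p_t\su=F(\su)$, with $\su=(\eta,\psi)$. Formula \eqref{shape} gives $\cL:=dF(\su)=\cG^{-1}\cA\cG$, where
\[
\cG=\begin{pmatrix}1&0\\-B&1\end{pmatrix},\qquad\cA=\begin{pmatrix}-\dv(V\,\cdot\,)&G\\-1-V\cdot\na B&-V\cdot\na\end{pmatrix}.
\]
Thus $\cL\in\bP^1$, and its second column annihilates constants.

The map $F$ is equivariant when a rigid motion acts on both $\su$ and $h$. By the chain rule, $Z^\ga F(\su)$ is a sum of terms
\begin{equation}\label{FdB}
d^jF^{(\ga_0)}(\su)(Z^{\ga_1}\su,\dots,Z^{\ga_j}\su),\qquad|\ga_0|+\dots+|\ga_j|=|\ga|,
\end{equation}
where the superscript denotes derivatives with respect to rigid motions of the bottom. By symmetry we may assume that $|\ga_1|$ is the largest of $|\ga_1|,\dots,|\ga_j|$. The others are then at most $N/2$. So \eqref{FdB} is a derivative of $\cL$, which lies in $\bP^1$, applied to $Z^{\ga_1}\su$. For $j=0$ we use $F^{(\ga)}(\su)=\int_0^1dF^{(\ga)}(s\su)\su\,ds$.

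We apply the same argument to $F-dF(0)$. The first row of $\cL-\cL(0)$ is a divergence of $\bP^0_0(\dot\eta,\na\dot\psi)$. To see this, write $G(\eta)-G(0)=\int_0^1dG(s\eta)(\eta)\,ds$, and use \eqref{shape}, (P1) and the symmetry of $G$. The second row lies in $\bP_0^1(\dot\eta,\na\dot\psi)$, and it enters $\cN$ through $i\Lam$. This proves (1).

\textbf{Step 2. Proof of (2).} The operator $q$ is real, so $\RE z_\ga=\Pi\sqrt aZ^\ga\eta$ and $\IM z_\ga=\Pi q\varphi_\ga$. Both $\Pi\sqrt a$ and $\Pi q$ are elliptic. Left parametrices and (P1) give \eqref{recon} for $|\ga|=N$.

For $|\ga|<N$, write $Z^{j\ga}=\p_jZ^\ga$. Then $\p_j\varphi_\ga=\varphi_{j\ga}-(\p_jB)Z^\ga\eta$. We invert the gradient at high frequency, first for $Z^\ga\eta$ and then for $\varphi_\ga$, and obtain
\[
Y_\ga\in\textstyle\sum_j\bP^{-1}Y_{j\ga}+\bP^{-M-2}Y_\ga .
\]
We iterate until we reach length $N$ or order $-M-2$. This takes at most $M+2$ steps.

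\textbf{Step 3. The good unknowns.} Put $y_\ga=\cG Z^\ga\su=(Z^\ga\eta,\varphi_\ga)$, and let $|\ga|=N$. The terms \eqref{FdB} with $|\ga_1|=N-1$ add up to a sum of terms $[Z,\cL]Z^{\ga'}\su$. Hence
\begin{equation}\label{eqy}
\p_ty_\ga=\widetilde\cA y_\ga+\sum_{|\ga'|=N-1}\cG[Z,\cL]\cG^{-1}y_{\ga'}+\sum_{|\ga'|\le N-2}\bP^1y_{\ga'},
\end{equation}
where $\widetilde\cA$ is $\cA$ with its lower left entry replaced by $-a$. At $\bu=0$, the operators in the two sums have Schwartz kernels. We have
\[
\cG[Z,\cL]\cG^{-1}=[Z,\cA]+[\cA,\cG'],\qquad\cG'=\begin{pmatrix}0&0\\-ZB&0\end{pmatrix}.
\]
The lower left entry of $[\cA,\cG']$ is $f\mapsto V\cdot\na(ZB\,f)-ZB\dv(Vf)$, which has order $0$. So the operators in the first sum have entries of order $1$, except for the lower left one, which has order $0$.

\textbf{Step 4. Symmetrization.} Let $\cT=\Pi(D)(\sqrt a,\,iq)$, so that $z_\ga=\cT y_\ga$. Let $\cB$ be the skew-adjoint part of $-V\cdot\na-i(\sqrt a\,q-q|_{\bu=0})$. Modulo $\bP^0$, we have $q^2=G$ and $-i\tL+\cB=-V\cdot\na-i\sqrt a\,q$. Therefore the row
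\[
\p_t\cT+\cT\widetilde\cA-(-i\tL+\cB)\cT
\]
has entries in $\bP^0$ and $\bP^{1/2}$. At $\bu=0$ it equals $(0,\Pi\cK)$.

Apply $\cT$ to \eqref{eqy}, and use (P1) in the second columns. Then $(\p_t+i\tL-\cB)z_\ga$ is a sum of terms $A_{\ga'}Y_{\ga'}$. Here $A_{\ga'}$ lies in $\bP^0$ if $|\ga'|=N$, in $\bP^1$ if $|\ga'|=N-1$, and in $\bP^{3/2}$ otherwise. The operators $A_{\ga'}(0)$ have Schwartz kernels, and they form $\cE$. Inserting \eqref{recon} in $(A_{\ga'}-A_{\ga'}(0))Y_{\ga'}$ proves (3).
\end{proof}

\subsection{A priori dispersive estimates}

Let $\de_0\le\de\ll1$. We assume that, on $[0,T]$ and for all $k$,
\begin{equation}\label{boot}
\begin{aligned}
\|\bz\|_{L^\infty L^2}&\le\de,\\
\|P_kZ^\ga u\|_{V^2}&\le\de\,k^{2/3}\jb k^{\sigma}&&\text{for }|\ga|\le N,\\
\|P_kZ^\ga u\|_{S_k}&\le\de\,k^{2/3}\jb k^{-4}&&\text{for }|\ga|\le N-2\sigma .
\end{aligned}
\end{equation}
Each unused vector field improves such bounds by a factor $\jb k^{-1}$. We measure decay by
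\[
\ka(t)=\sum_{|\ga|\le N-2\sigma}\sum_k\jb k^2\bigl(\|P_kZ^\ga u(t)\|_{L^8}+k^{-1}\|P_kZ^\ga u(t)\|_{L^\infty}\bigr).
\]
Since $\frac23+\frac25>1$, assumption \eqref{boot} and Bernstein's inequality give
\begin{equation}\label{kappa}
\|\ka\|_{L^2}+\|\ka\|_{L^\infty}\ls\de,\qquad\|\bu\|_{C^r}\ls\ka .
\end{equation}
The second line of \eqref{boot} bounds $\bY$ in $H^{-M-2}$. So \eqref{recon} yields
\begin{equation}\label{top}
\|\bY\|_{L^2}+\sum_{|\ga|\le N}\|Z^\ga u\|_{H^{-1/2}}\ls\de,\qquad\|(\bY-\bY^0,\bz-\bz^0)\|_{H^{-1}}\ls\de\ka .
\end{equation}
Integrating the vector fields by parts in $\bY^0$ and $\bz^0$, we deduce that
\begin{equation}\label{weak}
\|\jb x^{-N-2}(\bY,\bz)\|_{H^{-N-2}}\ls\ka .
\end{equation}
Finally we use Lemma \ref{lemRed} (1). There $\cR=O(\ka)$ in $\Psi^1$, and $Z^\ga\cN_3$ is obtained on replacing $\cR$ by $\cR-d\cR(0)[\bu]=O(\ka^2)$. Hence
\begin{gather}
\|P_kZ^\ga\cN\|_{L^2}\ls k\jb k^2\de\ka,\qquad\|P_kZ^\ga\cN_3\|_{L^2}\ls k\jb k^2\de\ka^2\qquad(|\ga|\le N),\label{N2}\\
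\|P_kZ^\ga\cN\|_{L^8}\ls k\,\ka^2\qquad(|\ga|\le N-2\sigma-2).\label{N8}
\end{gather}

\begin{prop}\label{propDisp}
Under \eqref{boot}, its last two lines hold with $\de$ replaced by $C(\de_0+\de^2)$. In particular $\|\ka\|_{L^2}\ls\de_0+\de^2$.
\end{prop}

\begin{proof}
\textbf{Step 1. The flat quadratic terms.} We claim that
\begin{equation}\label{quad}
\|\cI P_kZ^\ga\cN_2\|_{U^2}\ls\de^2k^{2/3}\jb k^\sigma,\qquad|\ga|\le N.
\end{equation}
The map $\cN_2$ is invariant under rigid motions, so Leibniz' rule applies to it. Thus $Z^\ga\cN_2$ is a sum of terms $m_0(D)(fg)$ with $m_0(D)\in\{\p_j,\Lam,\Lam^2\}$. Here $f$ and $g$ are obtained from $Z^{\ga_1}u$ and $Z^{\ga_2}u$, or their conjugates, by applying one of $1$, $\Lam$, $\p_j\Lam^{-1}$. We may assume that $|\ga_2|\le N/2$. By \eqref{boot},
\[
\|f_{k_1}\|_{V^2}\lss\de k_1^{2/3}\jb{k_1}^{\sigma},\qquad\|g_{k_2}\|_{V^2}+\|g_{k_2}\|_{L^2L^8}\ls\de k_2^{2/3}\jb{k_2}^{-3\sigma},
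\]
where a conjugated factor is measured through its conjugate. By (U2), we must sum $k|J|$ over $k_1,k_2$, where
\[
J=\iint v\,f_{k_1}g_{k_2}\,dx\,dt
\]
and $\bar v$ has frequency $\sim k$ and $V^2$ norm at most $1$. There are three cases.

\emph{(i) $k\sim k_{\max}$, and either $k_2\sim k$ or $k\le1$.} By \eqref{tri},
\[
k|J|\ls\de^2\min(k_1,k_2)^{1/6}k^{2/3}\jb k^{-\sigma}.
\]
The sum of these terms is $\ls\de^2k^{2/3}$.

\emph{(ii) $k_2\ll k_1\sim k$ and $k\ge1$.} Here we recover the lost derivatives by interpolation with the energy. From $\|\cdot\|_{V^3}\ls\|\cdot\|_{V^2}^{2/3}\|\cdot\|_{L^\infty L^2}^{1/3}$ and \eqref{top}, we get $\|f_{k_1}\|_{V^3}\lss\de k^{2\sigma/3}$. From (U4), \eqref{mod}, \eqref{equ} and \eqref{N2}, we get
\[
\|f_{k_1}^{\rm hi}\|_{L^2L^2}\lss\de\min(L^{-1/2}k^\sigma,L^{-1})\le\de L^{-5/8}k^{3\sigma/4},\qquad L\sim k_2/k.
\]
Now \eqref{split} and \eqref{L4} give $k|J|\lss\de^2k^{3\sigma/4}k_2^{2/3-5/8}\jb{k_2}^{-3\sigma}$. The sum is $\ls\de^2k^\sigma$, by the choice of $\sigma$.

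\emph{(iii) $k\ll k_1\sim k_2$.} Use \eqref{split} with $v$ as the first factor. By Bernstein's inequality, the term with $v^{\rm hi}$ is $\ls L^{-1/2}k^{1/4}\|f_{k_1}\|_{L^\infty L^2}\|g_{k_2}\|_{L^2L^8}$. In the other two terms, we put the factor of high modulation in $L^2L^2$ and apply Lemma \ref{lemTri} (2) to the remaining product. Together with \eqref{tri}, this gives
\[
k|J|\ls\de^2k^{1/2}k_1^{1/3}\min(1,k/k_1^2)^{1/4}.
\]
The sum over $k_1$ is dominated by $k_1\sim\sqrt k$, and is $\ls\de^2k^{2/3}$. This proves \eqref{quad}.

\textbf{Step 2. The other nonlinear terms.} Let $u^1=e^{-it\Lam}u_0+\cI\cN$. By \eqref{data}, \eqref{quad}, \eqref{N2} and \eqref{kappa},
\[
\bigl\|P_kZ^\ga\bigl(e^{-it\Lam}u_0+\cI(\cN_2+\cN_3)\bigr)\bigr\|_{U^2}\ls(\de_0+\de^2)k^{2/3}\jb k^\sigma,\qquad|\ga|\le N.
\]
This gives the required $V^2$ bound for this part of $u^1$. With \eqref{ang}, it gives the $S_k$ bound for $|\ga|\le N-2\sigma$.

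Next, $Z^\ga\cN_{\rm loc}$ is a sum of terms $m_0(D)F$. By Lemma \ref{lemDN} (3) and \eqref{top}, they satisfy $\|\jb x^2F\|_{H^{-1}}\ls\de\ka$. So \eqref{source} bounds $P_kZ^\ga\cI\cN_{\rm loc}$ in $V^2$ and in $S_k$ by $\lss\de^2k^{3/2}$, for $|\ga|\le N$. Hence $u^1$ satisfies the conclusion of the proposition.

\textbf{Step 3. The linear bottom term.} We have $u=u^1+\cI\cK\psi$. So $p=\na\psi$ solves \eqref{Volterra} with $p^1=\na\Lam^{-1}\IM u^1$. Lemma \ref{lemLAP} gives
\[
\|\na\psi\|_{L^2\cH}\ls\|p^1\|_{L^2L^\infty}\ls\de_0+\de^2 .
\]
For every $\ga$, the function $Z^\ga\cK\psi$ is the divergence of a field whose Schwartz seminorms are $\ls\|\na\psi\|_\cH$. A last application of \eqref{source} finishes the proof.
\end{proof}

\subsection{A priori energy estimate}

\begin{prop}\label{propEn}
Under \eqref{boot}, one has $\|\bz\|_{L^\infty L^2}^2\ls\de_0^2+\de^3$.
\end{prop}

\begin{proof}
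Put $\ell(t)=\|\jb x^{-3/4}\bz\|_{H^{-1/4}}$. We call a term \emph{negligible} if it is $O(\ka^2+\de\ka\ell)$. By \eqref{top}, the term $(Af\,|\,\bz)$ with $f\in\{\bz,\bar\bz,\bY\}$ is negligible whenever
\begin{equation}\label{negl}
A=O(\ka^2)\ \text{in }\Psi^0,\qquad\text{or}\qquad A=O(\ka)\ \text{in }\jb x^{-1}\Psi^{-1/2}.
\end{equation}

\textbf{Step 1. The weighted energy.} Let $\omega=\jb x-\jb x^{1/2}$. Then $\na^2\omega\ge\frac14\jb x^{-3/2}\mathrm{Id}$, and $|\p^\alpha\omega|\ls\jb x^{1-|\alpha|}$. Let $Q_0$ be the self-adjoint part of $C_0-\na\omega\cdot D\jb D^{-1}$, with $C_0$ so large that $Q_0\ge1$.

The spectrum of $\bz$ lies in $\{|\xi|\ge1\}$. On that set, put $m_j(\xi)=\xi_j\bigl(\Lam'(|\xi|)/(|\xi|\jb\xi)\bigr)^{1/2}$. This vector symbol is elliptic of order $-\frac14$. The symbolic calculus gives
\[
(i[\tL,Q_0]\bz\,|\,\bz)=-\sum_{j,l}\bigl(\p_j\p_l\omega\,m_j(D)\bz\,\big|\,m_l(D)\bz\bigr)+O\bigl(\|\jb x^{-1}\bz\|^2_{H^{-3/4}}\bigr),
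\]
because each remainder contains three derivatives of $\omega$. The sum is $\gtrsim\ell^2$. By compact embedding and \eqref{weak}, the last norm is at most $\vartheta\ell+C_\vartheta\ka$ for every $\vartheta>0$. Also, $(Q_0\cE\bY\,|\,\bz)=O(\ka^2)$ by \eqref{weak}.

The other terms of \eqref{eqz} contribute the operators $[Q_0,\cB]+2Q_0\cC$, $2Q_0\cC'$ and $2Q_0\cR$. We replace them by their linear parts in $\bu$, and get
\begin{equation}\label{en1}
\frac d{dt}(Q_0\bz\,|\,\bz)+c\,\ell^2\le\RE\bigl(A[\bu]\bz+A'[\bu]\bar\bz+A''[\bu]\bY\,\big|\,\bz\bigr)+\text{negligible terms}.
\end{equation}
The linear maps $A,A',A''$ have orders $0,0,-M$. They are \emph{admissible}, by which we mean finite sums of localized maps and of maps $\theta(x)A^\flat$, with $A^\flat$ covariant and $\theta\in\{1,\p_1\omega,\p_2\omega\}$. Indeed, a commutator with $\theta$ gains one order and a factor $\jb x^{-1}$.

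\textbf{Step 2. Time primitives.} A \emph{wave} is a finite vector $\bw$ of linear combinations of functions $m(D)Z^\ga u$ and $m(D)Z^\ga\bar u$. Here $|\ga|\le N/2$, and $m$ is a product of at most $2M+2$ factors $\Lam$ or $\xi_j/\Lam$. Thus $\bu$ is a wave. Let $I$ act as $i\Lam^{-1}$ on the terms in $u$, and as $-i\Lam^{-1}$ on the terms in $\bar u$. Then $\na I\bw$ and $I^{-1}\bw$ are waves with one more factor, and $\|(\bw,I\bw)\|_{C^r}\ls\ka$.

By \eqref{equ}, \eqref{N8} and Bernstein's inequality, we have in $C^r$
\begin{equation}\label{dtw}
\p_t\bw=I^{-1}\bw+\mathcal J'\na\psi+O(\ka^2),\qquad\p_tI\bw=\bw+\mathcal J\na\psi+O(\ka^2).
\end{equation}
The operators $\mathcal J'$ and $\mathcal J$ are combinations of $m(D)Z^\ga\na^*\sK$ and of $m(D)\Lam^{-1}Z^\ga\na^*\sK$, respectively. Each applies to a Schwartz function a multiplier with Mikhlin bounds at $\xi=0$. So both map $\cH$ continuously to $\jb x^{-2}C^\infty_b$.

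By Lemma \ref{lemLAP}, we can define $\mathbf d=(1+\sT(0)\sK)^{-1}\na\Lam^{-2}\eta$, and $\|\mathbf d\|_\cH\ls\ka$. The first equation of \eqref{WW} gives
\[
\p_t\na\Lam^{-2}\eta=(1+\sT(0)\sK)\na\psi+O(\ka^2).
\]
Hence $\p_t\mathbf d=\na\psi+O(\ka^2)$ in $\cH$. Therefore $\bw^1=I\bw-\mathcal J\mathbf d$ satisfies
\begin{equation}\label{prim}
\|\bw^1\|_{C^r}+\|\jb x(\bw^1-I\bw)\|_{C^r}\ls\ka,\qquad\|\p_t\bw^1-\bw\|_{C^r}\ls\ka^2 .
\end{equation}

\textbf{Step 3. Normal form corrections.} Let $Q=O(\ka)$ in $\Psi^0$ and $Q'=O(\ka)$ in $\Psi^{-1/2}$. Equation \eqref{eqz} gives
\begin{align*}
\frac d{dt}(Q\bz\,|\,\bz)&=\bigl((\p_tQ+i[\tL,Q])\bz\,\big|\,\bz\bigr)+O(\ka^2),\\
\frac d{dt}(Q'\bar\bz\,|\,\bz)&=\bigl((\p_tQ'+2iQ'\tL+i[\tL,Q'])\bar\bz\,\big|\,\bz\bigr)+O(\ka^2).
\end{align*}
No derivative is lost here. The operator $\cB$ contributes $[Q,\cB]$ and $Q'\bar\cB-\cB Q'$. Both are $O(\ka^2)$ in $\Psi^0$, since $\cB$ and $\bar\cB$ equal $-V\cdot\na$ modulo order $\frac12$.

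Let $A$ be admissible of order $m\le0$, with non-localized part $\sum\theta A^\flat$, and let $\bw$ be a wave. Take $Q=-A[\bw^1]$. By \eqref{prim}, modulo operators as in \eqref{negl},
\[
A[\bw]+\p_tQ+i[\tL,Q]=-i\sum\theta\,\bigl[\tL,A^\flat[I\bw]\bigr].
\]
By (P2) and covariance, the right side is an admissible map of order $m-\frac12$ applied to the wave $\na I\bw$.

Next take $Q'=\frac i2A[\bw]\tL^{-1}$. By \eqref{dtw}, again modulo \eqref{negl},
\[
A[\bw]+\p_tQ'+2iQ'\tL+i[\tL,Q']=\tfrac i2A[I^{-1}\bw]\tL^{-1}-\tfrac12\bigl[\tL,A[\bw]\bigr]\tL^{-1}.
\]
This is also an admissible map of order $m-\frac12$ applied to a wave.

We apply these two operations $2M$ times to the first two terms on the right of \eqref{en1}. This produces an energy $E=(Q_0\bz\,|\,\bz)+O(\ka)\|\bz\|_{L^2}^2\sim\|\bz\|^2_{L^2}$. In the remaining terms, which have order $-M$, the localized parts are negligible. By \eqref{top}, we may also replace $\bz,\bY$ by $\bz^0,\bY^0$ in them. So
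\begin{equation}\label{en2}
\frac{dE}{dt}+c\,\ell^2\le\sum\RE(\theta A^\flat[\bw]f\,|\,\bz^0)+C(\ka^2+\de\ka\ell).
\end{equation}
The sum is finite, each $A^\flat$ is covariant of order $-M$, each $\bw$ is a wave, and $f\in\{\bz^0,\bar\bz^0,\bY^0\}$.

\textbf{Step 4. The smoothing cubic terms.} For $1/p=1/p_1+1/p_2$, we have
\begin{equation}\label{Holder}
\|A^\flat[\bw]f\|_{W^{2\sigma,p}}\ls\|\jb D^{3-2\sigma}f\|_{L^{p_1}}\|\bw\|_{W^{r,p_2}}.
\end{equation}
Indeed, for $|\alpha|\le2\sigma$ the map $\p^\alpha A^\flat[\,\cdot\,]\jb D^{2\sigma-3}$ is covariant of order $-3$. Take a partition of unity $\sum_{n\in\mathbb Z^2}\chi_0(x-n)=1$, and use $\nu=3$ in Definition \ref{defclass}. The kernel of this operator is then bounded by
\[
C\jb{x-x'}^{-3}\sum_n\jb{x-n}^{-3}\|\chi_0(\cdot-n)\bw\|_{C^{r-2}},
\]
and \eqref{Holder} follows from the Sobolev, H\"older and Young inequalities.

Localize $f,\bw,\bz^0$ at frequencies $k_1,k_2,k_3$. Then $k_3\gtrsim1$, so $L\sim k_{\min}/k_{\max}$ in \eqref{L}. Split $\theta=\theta'+\theta''$, where $\theta'$ is a smooth cutoff of $\theta$ to $|\xi|\le L$.

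By covariance, $A^\flat$ is a bilinear Fourier multiplier. So \eqref{tri} applies to the term with $\theta'$. By \eqref{Holder} and \eqref{boot}, its integral over $[0,t]$ is
\[
\lss\de^3k_{\min}^{-1/2}\prod_jk_j^{2/3}\jb{k_j}^{-\sigma}.
\]
The sum over all frequencies is $\ls\de^3$.

Since $\na\theta\in\jb x^{-1}C_b^\infty$, the function $\theta''$ and its derivatives are $\ls\jb{Lx}^{-1}\le L^{-3/4}\jb x^{-3/4}$. We use \eqref{Holder} with $p=2$, and put $f$ in $L^\infty_t$ and $\bw$ in $L^2_t$. We take $(p_1,p_2)=(2,\infty)$ if $k_2\le k_1$, which gives a factor $k_2^{2/3+2/5}$. Otherwise we take $(p_1,p_2)=(\frac83,8)$, which gives $k_1^{2/3+1/4}$ by Bernstein's inequality. So the time integral of the term with $\theta''$ is
\[
\lss\de^2k_{\min}^{11/12-3/4}\prod_j\jb{k_j}^{-\sigma}\,\|\jb x^{-3/4}\bz^0\|_{L^2(0,t;H^{-1})}.
\]
This is summable too. By \eqref{top}, the last norm is $\ls\|\ell\|_{L^2(0,t)}+\de^2$.

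\textbf{Step 5. Conclusion.} We have $E(0)\ls\de_0^2$. Integrating \eqref{en2} gives
\[
\|\bz(t)\|_{L^2}^2+\|\ell\|^2_{L^2(0,t)}\ls\de_0^2+\|\ka\|^2_{L^2}+\de^3+\de^2\|\ell\|_{L^2(0,t)}.
\]
We absorb the last term and use Proposition \ref{propDisp} for $\|\ka\|_{L^2}$.
\end{proof}

\subsection{The proof of Theorem \ref{thm1}}

We use the following local theory, which holds for any bottom. Suppose that $H^\infty$ data stay at a positive distance from the bottom and that $\inf a>0$ initially. Then there is a unique maximal solution in $C([0,T^*);H^\infty)$. It can be continued as long as this distance and $a$ stay bounded below and $\|(\eta,\psi)\|_{H^5}$ stays bounded. See \cite{ABZ2} and \cite[Theorems 1.1 and 1.4]{dP}.

While it is small, the solution remains in $\cS$. Indeed, $\cG\p_j\su$ solves $\p_ty=\widetilde\cA y+f$, where $f\in C_t\cS$ by Lemma \ref{lemDN} (2). The symmetrization in Lemma \ref{lemRed}, with $\tL$ in place of $\Pi(2\xi)\Lam$ and without the outer cutoff, turns this into a linear system whose generator is skew-adjoint in $\Psi^1$ modulo $\Psi^0$. Such a system preserves every space $\jb x^{-\nu}H^s$. Hence all the computations above are justified, and the best constant $\de$ in \eqref{boot} is continuous in $T$.

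We may assume $\de_0>0$. For small $T$, assumption \eqref{boot} holds with $\de\ls\de_0$. Take $\de=C_1\de_0$. Propositions \ref{propDisp} and \ref{propEn} replace $\de$ in \eqref{boot} by $C(\de_0+\de^{3/2})$. This is less than $\de/2$ if $C_1$ is large and then $\de_*$ is small. By continuity, \eqref{boot} holds for every $T<T^*$.

In particular, $\eta$ and $a-1$ stay uniformly small, and $(\eta,\na\psi)$ stays bounded in $H^{N-1}$. By \eqref{WW}, $\|\psi\|_{L^2}$ grows at most linearly. So $T^*=\infty$, and \eqref{bounds} follows from \eqref{top} and \eqref{kappa}.

Each function $e^{it\Lam}P_ku(t)$ has finite $2$-variation, so it converges in $L^2$ as $t\to\infty$. The low frequencies are uniformly small by \eqref{boot}, and the high frequencies by \eqref{top}. Hence $e^{it\Lam}u(t)$ converges in $H^{N-2}$, and the limit lies in $H^{N-1}$. Negative times follow from the symmetry $(t,\eta,\psi)\mapsto(-t,\eta,-\psi)$.\qed

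\section{Proof of Theorem \ref{thm2}}

\subsection{Generic amplitudes}

Choose an open interval $J\supset[0,1]$ on which the depths $1-\beta b$ are uniformly bounded above and below. Let $\Sigma$ be the set of $\beta\in J$ for which there is a trapped mode. Then $0\notin\Sigma$, since $\Lam^2$ has no eigenvalue. We show that every accumulation point of $\Sigma$ in $J$ is an interior point of $\Sigma$. The set of accumulation points is then open and closed in $J$, and it misses $0$. So it is empty, and $\Sigma\cap[0,1]$ is finite.

\textbf{Step 1. An analytic family.} In the proof of Lemma \ref{lemDN}, the matrix $P$ is analytic in $\beta$ with values in $L^\infty$. So $W$ is analytic in $\beta$, with the bounds \eqref{W}. Write $\sS_\beta$ for $\sS(0)$. Then
\[
\cK_\beta=\sS_\beta^{-1}-\sS_0^{-1}=-\sS_\beta^{-1}(\sS_\beta-\sS_0)\sS_0^{-1}.
\]
Conjugation by $e^{c\jb x}$ changes $\sS_\beta$ by $O(|c|)$ in $\Psi^{-1}$, so these inverses are bounded with small exponential weights. Hence, for small $c>0$, the operators $\cK_\beta$ form an analytic family of compact operators from $e^{c\jb x}L^2$ to $e^{-c\jb x}L^2$.

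The spectral density of $\Lam^2$, as an operator from $e^{-c\jb x}L^2$ to $e^{c\jb x}L^2$, is analytic on $(0,\infty)$. So $(\Lam^2-\mu)^{-1}$ continues analytically from the upper half-plane across $(0,\infty)$. We argue as in Lemma \ref{lemLAP}. For real $\beta$, the operator $1+(\Lam^2-\mu)^{-1}\cK_\beta$ is invertible on $e^{c\jb x}L^2$ if $\IM\mu>0$. For $\mu>0$, it fails to be invertible exactly when $\mu$ is an eigenvalue of $G(0)$.

\textbf{Step 2. Real zeros persist.} Let $\beta_n\in\Sigma$ tend to $\beta_0\in J$, with $\beta_n\ne\beta_0$, and let $\mu_n$ be corresponding eigenvalues. The operator $1+\sT(\mu)\sK_\beta$ is jointly continuous in $(\beta,\mu)$, and it is invertible at $\mu=0$ and at $\mu=\infty$. So a subsequence of $(\mu_n)$ converges to some $\mu_0\in(0,\infty)$.

Near $(\beta_0,\mu_0)$, a finite rank reduction shows that the operator of Step 1 fails to be invertible exactly on the zero set of a holomorphic function $\Delta(\beta,\mu)$. For real $\beta$, this function has no zero with $\IM\mu>0$. In particular $\Delta(\beta_0,\cdot)\not\equiv0$.

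We may assume that $\beta_n-\beta_0$ has a constant sign $\iota$. By the theorems of Weierstrass and Puiseux, the zero set is a finite union of curves
\[
\beta=\beta_0+\iota\tau^p,\qquad\mu=f(\tau),
\]
with $f$ holomorphic near $\tau=0$. After multiplying $\tau$ by a root of unity, infinitely many points $(\beta_n,\mu_n)$ lie on one such curve, with parameters $\tau_n>0$. Since $f(\tau_n)$ is real, we have $f(\bar\tau)=\overline{f(\tau)}$.

Now let $\beta$ be any real number near $\beta_0$, and choose $\tau$ with $\iota\tau^p=\beta-\beta_0$. Both $f(\tau)$ and $\overline{f(\tau)}$ are zeros of $\Delta(\beta,\cdot)$. Neither lies in the upper half-plane, so $f(\tau)$ is real and $\beta\in\Sigma$. This proves (1).

\subsection{An explicit criterion}

Let $h$ be smooth, and let $\psi$ be a real trapped mode with eigenvalue $\mu>0$. By Lemma \ref{lemLAP}, $\psi\in\cS$. So its harmonic extension $\phi$ is smooth and rapidly decreasing. With $\mathbf m=(x,2y)$,
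\[
\dv_{x,y}\Bigl((\mathbf m\cdot\na_{x,y}\phi+\phi)\na_{x,y}\phi-\tfrac12|\na_{x,y}\phi|^2\,\mathbf m\Bigr)=(\p_y\phi)^2 .
\]
The flux through $y=0$ is $\mu\int(x\cdot\na\psi+\psi)\psi\,dx=0$. Integrating over the fluid and using the Neumann condition, we find
\[
\iint(\p_y\phi)^2\,dx\,dy+\frac12\int_{\R^2}(2h-x\cdot\na h)\,|\na_{x,y}\phi|^2\big|_{y=-h}\,dx=0 .
\]
If $x\cdot\na h\le2h$, then $\p_y\phi=0$, and so $\mu\psi=0$. This proves (2).\qed

\end{document}
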